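\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{mathtools,amssymb,enumitem,geometry,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{condition}[theorem]{Condition}
\newcommand{\htop}{h_{\mathrm{top}}}
\newcommand{\AAA}{\mathcal{A}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\SSS}{\mathcal{S}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\real}{\mathbb{R}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\ext}{{\textstyle\bigwedge}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Hom}{Hom}

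\begin{document}
\title[Horospherical Measures and Entropy Rigidity]{Horospherical Measures on Closed Manifolds and Katok's Entropy Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the invariant measure $\mu$ of the horospherical foliation of a closed manifold of negative curvature. For three-manifolds, we show that $\mu$ is absolutely continuous only if the curvature is constant. Equivalently, the Liouville measure has maximal entropy only for hyperbolic metrics, which is Katok's entropy conjecture in dimension three. In every dimension, we prove the conjecture for strictly $1/4$-pinched metrics, for metrics $C^3$ close to any locally symmetric metric, and for metrics with simple Lyapunov spectrum.
\end{abstract}

\maketitle

\section{Introduction}

The geodesic flow $g_t$ on the unit tangent bundle $M$ of a closed negatively curved manifold\footnote{Manifolds and metrics are $C^\infty$, and manifolds are connected.} $N$ of dimension $d+1$ is the basic example of a contact Anosov flow. It preserves the Liouville probability measure $m$. Its strong stable bundle $E_-$ is tangent to the horospherical foliation. Bowen and Marcus \cite{BM} showed that this foliation has a unique transverse invariant measure, up to scale. The product of that measure with the volume of the leaves is a probability measure $\mu$ on $M$. If $N$ is an oriented surface, $\mu$ is the limit of all horocycle averages.

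The speed of this convergence was found by Flaminio and Forni \cite{FF} in constant curvature. Following a program of Giulietti and Liverani \cite{GL}, Adam and Baladi \cite{AB} treated variable curvature under a bunching condition, using the transfer operator of $g_t$ with the potential $V$ defined by
\begin{equation}\label{weight}
|\det \D g_{-t}|_{E_-}|=\exp\int_0^tV\circ g_{-s}\,\dd s\, .
\end{equation}
As they recall when comparing their expansion with that of \cite{FF}, the hyperbolic case has three special features: the potential $V$ is the constant $\htop$, the measure $\mu$ is the volume, and the volume has maximal entropy. The same holds for all negatively curved locally symmetric spaces. For a general metric, $V$ is only known to be H\"older.

Katok's entropy conjecture, which goes back to \cite{Ka}, asserts that these features characterise the symmetric case:
\begin{equation}\label{conj}
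h_m(g_1)=\htop\quad\Longrightarrow\quad N\mbox{ is locally symmetric.}
\end{equation}
The hypothesis holds if and only if $\mu$ is absolutely continuous, and if and only if $V$ is cohomologous to a constant.

Katok proved \eqref{conj} for surfaces, using conformal uniformisation. Foulon \cite{Fo2} extended his theorem to three-dimensional contact Anosov flows. For three-dimensional volume preserving flows, see De Simoi--Leguil--Vinhage--Yang \cite{DLVY} and Gogolev \cite{Go}. In all these works $E_-$ is a line bundle. If $\dim N\ge3$, the results on \eqref{conj} known to us are perturbative. Flaminio \cite{Fl} considered curves of metrics through a real hyperbolic metric, and Humbert \cite{Hu} proved \eqref{conj} near real and complex hyperbolic metrics, in a topology involving many derivatives. Global results required stronger hypotheses, such as constant mean curvature of the horospheres (Foulon--Labourie \cite{FL}) or equality of all positive Lyapunov exponents along periodic orbits (Butler \cite{Bu}).

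Our main result, Theorem~\ref{t:main}, proves \eqref{conj} in each of the following cases:
\begin{enumerate}[label=(\roman*)]
\item $\dim N=3$, with no further assumption;
\item the curvature is strictly $1/4$-pinched, in any dimension;
\item the metric is $C^3$ close to a real, complex, quaternionic, or octonionic hyperbolic metric;
\item the Lyapunov exponents of $m$ are simple.
\end{enumerate}
In the last three cases, it is enough to assume that $V$ is cohomologous to some $C^\infty$ function. Corollary~\ref{c:main} restates the result in terms of $\mu$.

By the theorems of Benoist--Foulon--Labourie \cite{BFL} and Besson--Courtois--Gallot \cite{BCG}, it suffices to show that the Anosov splitting is $C^\infty$. The key idea is to read the hypothesis as a bilinear identity
\begin{equation}\label{bil}
A\wedge B=1\, ,
\end{equation}
where $A$ is a volume element of $E_+$ which is smooth along unstable leaves, and $B$ is a volume element of $E_-$ which is smooth along stable leaves. The two factors are rough in complementary directions. Theorem~\ref{t:inter} shows that such singularities cannot cancel by accident: \eqref{bil} is the consequence of linear constraints on $A$ and on $B$ separately, whose coefficients are smooth in the sense of Lusin (we say \emph{almost smooth}). These constraints force $E_+$ to contain a nonzero almost smooth invariant subbundle. This holds in all dimensions, without pinching. The assumptions (i)--(iv) are only used at the end, to show that the largest such subbundle is $E_+$.

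\smallskip

Here is the plan of the text. Section~\ref{s:to} gives Lasota--Yorke bounds for transfer operators acting on sections over stable plaques, and deduces that almost smooth invariant sections are smooth. Section~\ref{s:inter} is devoted to Theorem~\ref{t:inter}. The main result is stated and proved in Section~\ref{s:rig}. Appendices~\ref{a:svd} and~\ref{a:lusin} contain two lemmas of real analysis which involve no dynamics.

\smallskip

A few comments are in order.

\smallskip
(a) We do not prove \eqref{conj} in full generality. Corollary~\ref{c:crit} identifies the only case left: the symplectic pairing between the largest almost smooth invariant subbundles of $E_+$ and of $E_-$ would be degenerate.

\smallskip
(b) Theorem~\ref{t:inter} can be viewed as a bilinear version of Journ\'e's lemma \cite{Jo}. Regularity in the sense of Whitney on sets of large measure was used in hyperbolic dynamics by de la Llave \cite{Ll}. Choosing a maximal family of smooth relations is in the spirit of the matching functions of Gogolev and Rodriguez Hertz \cite{GRH}. Section~\ref{s:hull} uses Zimmer's algebraic hulls \cite{Zi}. The exclusion of invariant subbundles through foliations of the sphere at infinity follows \cite{Fo1,Ha,CNS}, and the continuity of invariant subbundles for nearly conformal cocycles is in the spirit of \cite{KS}.

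\smallskip
(c) The limited smoothness of $V$ restricts the anisotropic spaces available in \cite{AB}. Case (iv) contains all surfaces. It thus shows that this difficulty cannot be removed by adding a coboundary to make $V$ a $C^\infty$ function, unless the curvature is constant.

\section{The Transfer Operators and the Almost Smooth Bundles}\label{s:to}

\subsection{The Geodesic Flow. Cocycles. Transfer Operators on Stable Plaques}

From now on $N$ is closed, of dimension $d+1\ge2$, with sectional curvatures at most $-\lambda^2<0$. Let $X$ be the generator of $g_t$ and let $\upsilon$ be the contact form. The bundle $E=\ker\upsilon$ is $C^\infty$. It carries the invariant symplectic form $\omega=\dd\upsilon|_E$, and $E=E_+\oplus E_-$, where $E_\pm$ are H\"older and Lagrangian. The flip $\iota(v)=-v$ preserves $m$, conjugates $g_t$ to $g_{-t}$, and exchanges $E_+$ and $E_-$.

We use freely the following classical facts, see \cite{FH}. The measure $m$ is mixing. The leaves of the invariant foliations are $C^\infty$, and depend continuously on the point in the $C^\infty$ topology. Weak leaves are dense. Holonomies are H\"older, and absolutely continuous with positive continuous Jacobians. Below, ``stable leaf'' means strong stable leaf, and ``almost everywhere'' refers to $m$, or to the volume of a leaf.

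Endow the stable leaves with the metric of the horospheres, so that $g_t$ contracts lengths at least by $e^{-\lambda t}$ for $t\ge0$. Multiply this metric by a large constant, so that balls of radius two are embedded discs. Let $W(z,\delta)$ be the closed ball of radius $\delta$ about $z$ in its stable leaf. We call $W(z)=W(z,1)$ a \emph{stable plaque}.

A \emph{cocycle} is a $C^\infty$ Euclidean vector bundle $\EE\to M$, with a $C^\infty$ lift $G_t$ of the flow which is linear on the fibres. We fix $\Lambda>0$ such that $\|G_t\|\le e^{\Lambda|t|}$. Duals, sums, and exterior powers of cocycles are cocycles. Measurable invariant objects are taken to be strictly invariant on an invariant set of full measure. By ergodicity, an invariant subbundle has constant rank. By Poincar\'e recurrence,
\begin{equation}\label{zero}
\mbox{a nonzero measurable invariant section has Lyapunov exponent zero.}
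\end{equation}
This also applies to bundles built from measurable invariant subbundles and quotients.

For a section $\sigma$ of $\EE$ over $W(z)$, let $\|\sigma\|_k$ be the sum of the $L^\infty$ norms of its weak derivatives of order at most $k$ along the plaque, for a fixed connection. We say that $\sigma$ is of \emph{class $k$} if $\|\sigma\|_k<\infty$. If $z_n\to z$, a sequence of sections over $W(z_n)$ which is bounded for $\|\cdot\|_k$ has a subsequence converging in $C^{k-1}$, and the limit obeys the same bound. The transfer operator
\[
\LL_t\sigma=G_{-t}(\sigma\circ g_t)\, ,\qquad t\ge0\, ,
\]
maps sections over $W(z,e^{-\lambda t})$ to sections over $W(g_{-t}z)$.

\subsection{Lasota--Yorke Bounds. Tame Sections}

\begin{lemma}[Lasota--Yorke Inequality]\label{l:LY}
For each $k\ge1$ there exists $C_k<\infty$ such that, for all $z\in M$, all $t\ge0$, and all sections $\sigma$ of class $k$ over $W(z)$,
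\[
e^{-\Lambda t}|\sigma(z)|\le\|\LL_t\sigma\|_k\le C_ke^{\Lambda t}\bigl(e^{-k\lambda t}\|\sigma\|_k+\|\sigma\|_{k-1}\bigr)\, .
\]
The norms on the right may be taken over $W(z,e^{-\lambda t})$.
\end{lemma}

\begin{proof}
The lower bound is obtained by evaluating at $g_{-t}z$. Along a stable plaque, each derivative of positive order of $g_t$ is $O(e^{-\lambda t})$, and each derivative of $w\mapsto G_t(w)^{-1}$ is $O(e^{\Lambda t})$. Indeed, by induction on the order, the higher derivatives solve the linear variational equations with source terms $O(e^{-2\lambda t})$ and $O(e^{(\Lambda-\lambda)t})$, respectively, and Duhamel's formula applies. Now differentiate $\LL_t\sigma$ at most $k$ times. The only term containing $k$ derivatives of $\sigma$ also contains $k$ factors $\D g_t|_{E_-}$.
\end{proof}

Set $\kappa=k\lambda-\Lambda-1$. We always take $k$ large enough that $\kappa\ge\Lambda+1$, and we fix $T=T_k\ge1$ with $e^T\ge2C_k$. The lemma then gives $\epsilon_k>0$ and $C'_k<\infty$ such that, for any $b\ge0$,
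\begin{equation}\label{LY2}
\|\sigma\|_{k-1}\le\epsilon_k\|\sigma\|_k+b\quad\Longrightarrow\quad
\|\LL_T\sigma\|_k\le e^{-\kappa T}\|\sigma\|_k+C'_kb\, .
\end{equation}
We shall use \eqref{LY2} three times, with three different choices of $b$.

\begin{lemma}[Frequency of Tame Times]\label{l:tame}
For each large $k$ there exist $R_k<\infty$ and $c_k>0$ with the following property. Call a section over a plaque \emph{tame} if $0<\|\sigma\|_k\le R_k\|\sigma\|_0$. If $\sigma$ is of class $k$ over $W(z)$ and $\sigma(z)\ne0$, then the integers $j\ge0$ such that $\LL_{jT}\sigma$ is tame have lower density at least $c_k$.
\end{lemma}

\begin{proof}
Put $n_j=\|\LL_{jT}\sigma\|_k$. By interpolation, \eqref{LY2} applies with $b=C\|\sigma\|_0$. Hence, for large enough $R_k$, we have $n_{j+1}\le2e^{-\kappa T}n_j\le(2/e)e^{-\Lambda T}n_j$ if $\LL_{jT}\sigma$ is not tame. For every $j$ we have $n_{j+1}\le2C_ke^{\Lambda T}n_j$. Since $e^{\Lambda jT}n_j\ge|\sigma(z)|>0$, the claim follows.
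\end{proof}

\subsection{Almost Smooth Sections and Subbundles}

\begin{definition}[Almost Smooth Sections]\label{d:as}
A measurable section of a $C^\infty$ fibre bundle over $M$ is almost smooth if, for each $k$, almost all of $M$ is covered by countably many measurable sets on each of which it agrees with a local $C^k$ section. A measurable subbundle is almost smooth if the corresponding section of the Grassmann bundle is.
\end{definition}

Two $C^k$ sections which agree on a measurable set have the same $k$-jet at its density points. So an almost smooth tensor has derivatives, defined almost everywhere, and these are almost smooth. The usual identities of differential calculus hold almost everywhere, and derivatives commute with diffeomorphisms. Sums, intersections, kernels, images, and symplectic orthogonals of almost smooth objects are almost smooth, since they are given by smooth formulas on the set where a given minor is maximal among the nonzero ones. For the same reason, a solvable linear equation with almost smooth coefficients has an almost smooth solution.

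Without invariance, Definition~\ref{d:as} does not even imply local boundedness. Invariance improves it considerably.

\begin{lemma}[Smoothness Along Almost Every Leaf]\label{l:leaf}
Let $F$ be an almost smooth invariant subbundle, or section, of a cocycle. For almost every $z$, the restriction of $F$ to the stable leaf of $z$ agrees almost everywhere with a $C^\infty$ subbundle, or section, over this leaf. The same holds for weak unstable leaves.
\end{lemma}

\begin{proof}
Let $F$ be a subbundle. Passing to an exterior power, we may assume that it has rank one. Fix a large $k$. For $\epsilon\in(0,1/4)$, there is a global $C^k$ section $\tau$ which spans $F$ on a set of measure $>1-\epsilon$. Apply Lemma~\ref{l:tame} at each point of this set. By Fatou's lemma and invariance of $m$, there is $j$ such that the global section $\tau'=\LL_{jT}\tau$ is tame over $W(z)$ for all $z$ in a set of measure at least $c_k/2$. Moreover, $\tau'$ lies in $F$ outside a set of measure $\epsilon$. By absolute continuity and Markov's inequality, this last set meets $W(z)$ in volume at most $\sqrt\epsilon$, unless $z$ belongs to a set of measure $O(\sqrt\epsilon)$.

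Let $\epsilon\to0$ along a sequence. The points $z$ which have both properties infinitely often form a set of positive measure. For such $z$, normalise the sections $\tau'$ and take a uniform limit. We get a nonzero section of class $k$ over $W(z)$ which lies in $F$ almost everywhere.

Call $z$ good if, on some $W(z,\delta)$, the bundle $F$ agrees almost everywhere with a bundle of class $k$. By the above and absolute continuity, the set of good points is not null. Fix $\delta$ which works on a set of positive measure. Almost every forward orbit visits this set at arbitrarily large times $t$, and the discs $g_{-t}W(g_tz,\delta)$ exhaust the leaf of $z$. Since $k$ is arbitrary, this proves the first claim.

For an invariant section $\sigma$, apply this to the line spanned by $(\sigma,1)$ in $\EE\oplus\real$. It follows that $\sigma$ has a smooth version near almost every point in its leaf, and we exhaust the leaf as before. Reversing time gives the claims for strong unstable leaves. Invariance extends them to weak unstable leaves.
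\end{proof}

We need the following form of Hopf's argument. Suppose that a measurable section has $\beta$-H\"older versions, with a fixed constant, on almost every stable plaque and almost every weak unstable plaque. Then it has a $\beta$-H\"older version on $M$. Indeed, by absolute continuity, for almost every pair of nearby points $z,z'$ the two versions agree at $z$, at $z'$, and at the point where $W(z)$ meets the weak unstable plaque of $z'$.

\begin{proposition}[Almost Smooth Invariant Sections Are Smooth]\label{p:smooth}
An almost smooth invariant section $\sigma$ of a cocycle agrees almost everywhere with a $C^\infty$ section.
\end{proposition}

\begin{proof}
Let $\sigma_-$ and $\sigma_+$ be the versions along stable and weak unstable leaves given by Lemma~\ref{l:leaf}. On almost every weak unstable leaf, $\sigma_-=\sigma_+$ almost everywhere. Fix a large $k$ and a small $\epsilon>0$. Choose finitely many compact discs in such leaves, whose union $\Sigma$ meets every stable plaque in an $\epsilon$-dense set. Then $b=\sup_\Sigma|\sigma_+|$ is finite.

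By absolute continuity, for almost every $z$ we have $\sigma_-=\sigma_+$ at all points of $W(z)\cap\Sigma$. So $\|\sigma_-\|_0\le C\epsilon\|\sigma_-\|_1+b$ over $W(z)$. If $\epsilon$ is small enough, interpolation gives $\|\sigma_-\|_{k-1}\le\epsilon_k\|\sigma_-\|_k+Cb$. Let $n(z)<\infty$ be the norm $\|\sigma_-\|_k$ over $W(z)$. By \eqref{LY2} and invariance,
\begin{equation}\label{maxp}
n(z)\le\tfrac12\,n(g_Tz)+C'\qquad\mbox{for almost every }z\, .
\end{equation}
Iterating \eqref{maxp} and using recurrence, we find $n\le2C'$ almost everywhere. The same argument applies along unstable leaves. Thus $\sigma$ has a continuous version. By continuity, this version is uniformly of class $k$, for each $k$, along all stable and weak unstable plaques. Journ\'e's lemma \cite{Jo} says that a function which is uniformly $C^\infty$ along two transverse continuous foliations with uniformly $C^\infty$ leaves is $C^\infty$.
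\end{proof}

\section{Interposition of an Almost Smooth Bundle}\label{s:inter}

This section contains the main analytic step.

\begin{theorem}[Interposition]\label{t:inter}
Let $\AAA\subset\BB\subsetneq\EE$ be continuous invariant subbundles of a cocycle. Assume that $\AAA$ has rank one, is H\"older, and is uniformly $C^\infty$ along weak unstable plaques. Assume that $\BB$ is $C^\infty$ along each stable leaf. Then there exists an almost smooth invariant subbundle $\FF$ such that $\AAA\subset\FF\subset\BB$ almost everywhere.
\end{theorem}

On almost every stable leaf, $\FF$ will be the smallest smooth bundle containing $\AAA$. The point is to control its dependence on the leaf.

\subsection{Relations Along Stable Plaques}

Let $\RR\subset\EE^*$ be the annihilator of $\AAA$. A \emph{relation} is a section of $\EE^*$ over a stable plaque, with values in $\RR$. Let $r_k$ be the largest $j$ such that some plaque carries a nonzero section of $\ext^j\EE^*$ of class $k$ with values in $\ext^j\RR$. Since the annihilator of $\BB$ provides smooth relations, $r_k\ge1$. The sequence $r_k$ is nonincreasing, so it equals some $r\ge1$ for all $k\ge k_0$.

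For $k\ge k_0$, let $\Omega_{k,R}$ be the closed set of those $z$ such that $W(z)$ carries a section $\sigma$ with values in $\ext^r\RR$, with $|\sigma(z)|=1$ and $\|\sigma\|_k\le R$. Using cutoff functions, we see that $\Omega_k=\bigcup_R\Omega_{k,R}$ is flow invariant.

Let $z$ and $\sigma$ be as above. By maximality of $r$, every relation $\tau$ of class $k_0$ over $W(z)$ satisfies $\tau\wedge\sigma=0$. On the other hand, the contractions of $\sigma$ with smooth sections of $\ext^{r-1}\EE$ are relations of class $k$, and their values at $z$ span at least $r$ dimensions. Hence $\sigma(z)$ is decomposable, and it represents the $r$-plane
\[
\SSS_z=\{\tau(z)\mid\tau\mbox{ is a relation of class $k_0$ over }W(z)\}\, .
\]
This description shows that $\SSS$ is invariant, lies in $\RR$, and contains the annihilator of $\BB$. By compactness, $\SSS$ is continuous on each $\Omega_{k,R}$. It remains to show that $\SSS$ is defined almost everywhere and almost smooth, since its annihilator $\FF$ then satisfies Theorem~\ref{t:inter}.

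\begin{lemma}[Relations on Almost Every Plaque]\label{l:ae}
For all large $k$ we have $m(\Omega_k)=1$.
\end{lemma}

\begin{proof}
The points whose orbit under $g_{-T}$ equidistributes towards $m$ form a nonempty union of weak unstable leaves. So they meet every open subset of a stable leaf, and there is such a point $z$ in $\Omega_k$. Let $\sigma$ be a corresponding section over $W(z)$. Let $K$ be the closed set of points whose plaque carries a tame section with values in $\ext^r\RR$. By Lemma~\ref{l:tame}, the orbit $g_{-jT}z$ visits $K$ with positive frequency. Since $K$ is closed, $m(K)>0$. Each plaque centred in $K$ meets $\Omega_k$ in a set of positive volume. So $m(\Omega_k)>0$ by absolute continuity, and we conclude by ergodicity.
\end{proof}

The next lemma makes the maximality of $r$ quantitative, at all points and all scales.

\begin{lemma}[Approximate Relations]\label{l:loj}
There exists $K_0<\infty$ with the following property. For each large $k$ there exists $C<\infty$ such that, for all $z\in M$, all $\delta\in(0,1)$, and all sections $\sigma$ of $\ext^{r+1}\EE^*$ of class $k$ over $W(z,\delta)$,
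\[
|\sigma(z)|\le C\delta^{-K_0}\bigl(\delta^k\|\sigma\|_k+|\sigma|_*\bigr)\, ,
\qquad\mbox{where }|\sigma|_*=\sup\dist(\sigma,\ext^{r+1}\RR)\, .
\]
\end{lemma}

\begin{proof}
For sections over a whole plaque we have
\begin{equation}\label{ehr}
\|\sigma\|_{k-1}\le\epsilon_k\|\sigma\|_k+C|\sigma|_*\, ,
\end{equation}
with $C$ independent of the plaque. Otherwise, there would be sections with $\|\sigma_n\|_{k-1}=1$, $\|\sigma_n\|_k\le1/\epsilon_k$, and $|\sigma_n|_*\to0$. A limit would be a nonzero section of class $k$ with values in $\ext^{r+1}\RR$, contradicting $r_k=r$.

Let $t_0$ be the least multiple of $T$ such that $e^{-\lambda t_0}\le\delta$. For $t\ge t_0$, the section $\LL_t\sigma$ is defined over a whole plaque. Since $\RR$ is invariant, $|\LL_t\sigma|_*\le e^{\Lambda t}|\sigma|_*$. Also, $\|\LL_{t_0}\sigma\|_k\le Ce^{\Lambda t_0}\|\sigma\|_k$. Applying \eqref{LY2} and \eqref{ehr} at the multiples of $T$ between $t_0$ and $2t_0$, we get
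\[
e^{-2\Lambda t_0}|\sigma(z)|\le\|\LL_{2t_0}\sigma\|_k\le Ce^{(\Lambda-\kappa)t_0}\|\sigma\|_k+Ce^{2\Lambda t_0}|\sigma|_*\, .
\]
This is the claim, with $K_0=(4\Lambda+1)/\lambda$.
\end{proof}

\subsection{Extending a Relation off Its Plaque}

We now use the smoothness of $\AAA$ along weak unstable leaves. We work in a small chart with coordinates $(x,y)\in\real^{d+1}\times\real^d$, whose axes are tangent at the origin to the weak unstable and the stable leaf. We trivialise $\EE$ there, and we let $a$ be a unit section of $\AAA$. Stable plaques are graphs over $y$. Weak unstable plaques are graphs $y=Y_\eta(x)$, labelled by $\eta=Y_\eta(0)$. Put $a_\eta(x)=a(x,Y_\eta(x))$. All $x$-derivatives of $Y_\eta$ and $a_\eta$ are bounded uniformly in $\eta$. The map $(x,\eta)\mapsto(x,Y_\eta(x))$, its inverse, and $a_\eta(x)$ are $\theta$-H\"older for some $\theta\in(0,1)$. The measure $\dd x\,\dd\eta$ is equivalent to $m$.

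\begin{lemma}[Approximate Extension]\label{l:extend}
There exist $q'\ge4$ and $c>0$ such that the following holds for each integer $L>d$ and almost every $z_0$ near the origin. If $\tau$ is a relation of class $L+1$ over $W(z_0)$, then for all small enough $\rho\in\{2^{-j}\mid j\ge1\}$ there is a section $\tilde\tau$ of $\EE^*$ over the ball of radius $\rho^{q'}$ about $z_0$ in $M$, with
\[
|\tilde\tau(z_0)-\tau(z_0)|\le C\rho\, ,\qquad
|\partial^\beta\tilde\tau|\le C\rho^{-2|\beta|}\quad(|\beta|\le L+1)\, ,\qquad
|\langle\tilde\tau,a\rangle|\le C\rho^{cL-2}\, .
\]
Here $C$ may depend on $L$, $z_0$, and $\tau$, but not on $\rho$.
\end{lemma}

\begin{proof}
Fix $q>4/\theta$ and $q'>q/\theta$. For each label $\eta_0$, let $I=I(\eta_0)$ be the ball of radius $\rho^q$ about the point $\eta_c$ of the lattice $(\rho^q/d)\mathbb Z^d$ nearest to $\eta_0$. Given $I$, replace the coordinate $y$ by $y-Y_{\eta_c}(x)$. This change has uniformly bounded derivatives. For small $\rho$, we then have $|Y_\eta|\le\rho^4$ for all $\eta\in I$. Moreover, the plaques with labels in $I$ cover the ball of radius $\rho^{q'}$ about any point with label $\eta_0$.

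Let $\PP$ be the space of $\EE^*$-valued polynomials in $y$ of degree at most $L$. Let $|P|$ be the quadratic mean of $P$ on $\{|y|\le\rho^2\}$. On this ball, $|\partial_y^\beta P|\le C\rho^{-2|\beta|}|P|$. Endow $I$ with normalised Lebesgue measure, and define
\[
Q(x)\colon\PP\to L^2(I)\oplus\PP\, ,\qquad
Q(x)P=\bigl(\eta\mapsto\langle P(Y_\eta(x)),a_\eta(x)\rangle\, ,\ \rho^LP\bigr)\, .
\]
Each derivative of $Q$ is $O(\rho^{-2L})$, and $\|Q(x)P\|\ge\rho^L|P|$. We apply Lemma~\ref{l:svd}. For all $x_0$ outside a set of measure $O(\rho^{c_1})$, where $c_1=c_1(L)>0$, it gives linear maps $P\mapsto P_x$ of $\PP$, defined for $|x-x_0|\le\rho$, with $P_{x_0}=P$ and
\begin{equation}\label{two}
|\partial_x^\beta P_x|\le C\rho^{-|\beta|}|P|\, ,\qquad
\|\partial_x^\beta(Q(x)P_x)\|\le C\rho^{-|\beta|}\|Q(x_0)P\|\, ,\qquad|\beta|\le L+1\, .
\end{equation}
The constants are uniform in $I$. By Fubini and Borel--Cantelli, for almost every $z_0$, with coordinate $x_0$ and label $\eta_0$, the bounds \eqref{two} hold for $I(\eta_0)$ and all small dyadic $\rho$. Fix such a point $z_0$.

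Write $W(z_0)$ as a graph $x=\gamma(y)$, and view $\tau$ as a function of $y$. For $|y|\le\rho^2$ we have $|\gamma(y)-x_0|\le C\rho^2$. By the first bound in \eqref{two}, the derivatives of order $j\le L+1$ of $y\mapsto P_{\gamma(y)}(y)-P(y)$ are $O(\rho^{1-2j}|P|)$ there. So the map sending $P$ to the Taylor polynomial of degree $L$ of $P_{\gamma(y)}(y)$ at $y=0$ is $O(\rho)$ close to the identity of $\PP$. We may therefore choose $P$, with $|P|\le C$, such that this Taylor polynomial equals that of $\tau$. Put
\[
\tilde\tau(x,y)=P_x(y)\, .
\]
The second claimed bound follows from \eqref{two}. Taylor's formula gives
\begin{equation}\label{onleaf}
|\tilde\tau(\gamma(y),y)-\tau(y)|\le C\rho^{2L+2}\qquad\mbox{for }|y|\le\rho^4\, ,
\end{equation}
which implies the first claimed bound.

For the third one, let $u(x,\eta)=\langle P_x(Y_\eta(x)),a_\eta(x)\rangle$ be the first component of $Q(x)P_x$. The second bound in \eqref{two} and the Sobolev inequality on the ball $|x-x_0|\le\rho$ give
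\[
\bigl\|\sup\nolimits_x|\nabla_xu(x,\cdot)|\bigr\|_{L^2(I)}\le C\rho^{-1}\|Q(x_0)P\|\, .
\]
The plaque with label $\eta\in I$ meets $W(z_0)$ at a point whose coordinate $x_\eta$ satisfies $|x_\eta-x_0|\le C\rho^4$. Since $\tau$ is a relation, \eqref{onleaf} gives $|u(x_\eta,\eta)|\le C\rho^{2L+2}$. Hence
\[
\|Q(x_0)P\|\le\|u(x_0,\cdot)\|_{L^2(I)}+\rho^L|P|\le C\rho^3\|Q(x_0)P\|+C\rho^L\, .
\]
So $\|Q(x_0)P\|\le C\rho^L$ for small $\rho$. Using \eqref{two} again, $\|u(x,\cdot)\|_{L^2(I)}\le C\rho^L$ whenever $|x-x_0|\le\rho$. Finally, $u(x,\cdot)$ is bounded, and it is $\theta$-H\"older with constant $C\rho^{-2}$. Thus $v=\sup_I|u(x,\cdot)|$ satisfies $v^2(v\rho^2)^{d/\theta}\le C\rho^{2L}$. This is the third bound, with $c=2/(2+d/\theta)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:inter}]
Fix $K\ge1$. Let $L$ be large, to be chosen below, and put $k=L+1$. By Lemma~\ref{l:ae}, almost every $z_0$ belongs to some $\Omega_{k,R}$, is a density point of this set, and satisfies Lemma~\ref{l:extend}. Choose relations $\tau_1,\dots,\tau_r$ of class $k$ over $W(z_0)$ whose values form a basis of $\SSS_{z_0}$. Let $\tilde\tau_1,\dots,\tilde\tau_r$ be their extensions at scale $\rho$, and put $\delta=\rho^{q'+1}$. On the ball $\mathbb B(z_0,\delta)$ of $M$, the $\tilde\tau_i$ are uniformly independent.

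Let $z\in\mathbb B(z_0,\delta)\cap\Omega_{k,R}$, and let $\sigma$ be a corresponding section over $W(z)$. For small $\rho$, the $\tilde\tau_i$ are defined on $W(z,\delta)$. Applying Lemma~\ref{l:loj} to $\tilde\tau_i\wedge\sigma$, we find
\[
\dist(\tilde\tau_i(z),\SSS_z)=|\tilde\tau_i(z)\wedge\sigma(z)|
\le C\delta^{-K_0}\bigl((\delta/\rho^2)^{L+1}+\rho^{cL-2}\bigr)\, .
\]
Since $K_0$, $q'$, and $c$ do not depend on $L$, the right-hand side is $O(\delta^K)$ if $L$ is large enough.

The orthogonal projector onto the span of the $\tilde\tau_i$ has derivatives of order $L+1$ bounded by $C\rho^{-2L-2}$. On $\mathbb B(z_0,\delta)$ it is therefore within $O(\delta^K)$ of its Taylor polynomial of degree $L$. So the orthogonal projector onto $\SSS$ is within $O(\delta^K)$ of this polynomial on $\mathbb B(z_0,\delta)\cap\Omega_{k,R}$. The radii $\delta$ form a geometric sequence, and $K$ is arbitrary. By Lemma~\ref{l:lusin}, the bundle $\SSS$ is almost smooth.
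\end{proof}

\section{Rigidity of the Horospherical Measure}\label{s:rig}

\subsection{The Potential $V$. The Volume Elements $A$ and $B$}

Recall $V$ from \eqref{weight}. The measure $m$ is the equilibrium state of $-V$, and the pressure of $-V$ is zero. Two H\"older potentials have the same equilibrium state if and only if their difference is cohomologous to a constant \cite{FH}. So $h_m(g_1)=\htop$ if and only if the following condition holds with $\varphi\equiv\htop$.

\begin{condition}[Smooth Potential up to a Coboundary]\label{cnd}
We have $V=\varphi+Xf$, where $\varphi\in C^\infty(M)$ and $f$ is H\"older.
\end{condition}

This condition lifts to finite covers, and local symmetry is a local property. We therefore assume in the proofs that $N$ is oriented, so that $E_\pm$ are oriented. We identify $\ext^{2d}E$ with $\real$ by means of $\omega^d$.

\begin{lemma}[The Bilinear Identity]\label{l:AB}
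Assume Condition~\ref{cnd}, and put $\varphi_t=\int_0^t\varphi\circ g_s\,\dd s$. There are H\"older sections $A$ of $\ext^dE_+$ and $B$ of $\ext^dE_-$ such that
\[
A\wedge B=1\, ,\qquad \D g_tA=e^{\varphi_t}A\circ g_t\, ,\qquad \D g_tB=e^{-\varphi_t}B\circ g_t\, .
\]
Let the flow act on $\EE=\ext^dE\oplus\real$ by $(\D g_t,e^{\varphi_t})$. Then there is an almost smooth invariant subbundle $\FF\subset\EE$ such that, almost everywhere,
\begin{equation}\label{sand}
(A,1)\in\FF\subset\{(w,s)\mid w\wedge B=s\}\, .
\end{equation}
\end{lemma}

\begin{proof}
Let $B$ be $e^{-f}$ times the unit section of $\ext^dE_-$, and define $A$ by $A\wedge B=1$. The transformation rules follow from \eqref{weight} and the invariance of $\omega$. The function $\psi=V-\varphi$ is uniformly $C^\infty$ along stable plaques. For $z'\in W(z)$ we have
\[
f(z)-f(z')=\int_0^\infty\bigl(\psi(g_tz')-\psi(g_tz)\bigr)\,\dd t\, .
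\]
As in \cite{LMM}, we may differentiate in $z'$ under the integral any number of times. So $B$ is uniformly $C^\infty$ along stable plaques. The same argument in negative time, applied to $\log|A|$, shows that $A$ is uniformly $C^\infty$ along weak unstable plaques. Since $\varphi$ is $C^\infty$, the bundle $\EE$ is a cocycle. Theorem~\ref{t:inter} applies to $\AAA=\real(A,1)$ and to the hyperplane $\BB$ in \eqref{sand}.
\end{proof}

\subsection{Main Result: Entropy Rigidity (Theorem~\ref{t:main})}

We say that $N$ is \emph{strictly $1/4$-pinched} if, after rescaling the metric, all its sectional curvatures lie in $(-4,-1]$.

\begin{theorem}[Entropy Rigidity]\label{t:main}
Let $N$ be a closed $C^\infty$ Riemannian manifold of negative sectional curvature whose Liouville measure has maximal entropy. Then $N$ is locally symmetric in each of the following cases:
\begin{enumerate}[label=(\roman*)]
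\item $\dim N=3$.
\item $N$ is strictly $1/4$-pinched.
\item The metric lies in a sufficiently small $C^3$ neighbourhood of a given negatively curved locally symmetric metric on $N$.
\item The Lyapunov exponents of $m$ on $E_+$ are simple.\footnote{No locally symmetric space of dimension at least three has this property. In those dimensions, the conclusion is thus that $h_m(g_1)<\htop$ whenever the exponents are simple.}
\end{enumerate}
In cases (ii)--(iv), the assumption on the entropy may be replaced by Condition~\ref{cnd}.
\end{theorem}

The proof occupies \S\S\ref{s:hull}--\ref{s:rest}. We first draw the consequence for $\mu$.

\begin{corollary}[Absolute Continuity of the Horospherical Measure]\label{c:main}
Let $N$ be closed and negatively curved. In each of the cases (i)--(iv), the measure $\mu$ is absolutely continuous if and only if $N$ is locally symmetric.
\end{corollary}

\begin{proof}
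The transverse measure of \cite{BM} is the Margulis measure on weak unstable leaves. It is equivalent to the conditional measures of the measure of maximal entropy on these leaves. So $\mu$ is absolutely continuous if and only if the measure of maximal entropy is the SRB measure, which is $m$. This holds for locally symmetric spaces, where $V$ is constant. The converse is Theorem~\ref{t:main}.
\end{proof}

We shall use the following known result. For surfaces it is due to Ghys \cite{Gh}. In higher dimensions, \cite{BFL} gives a $C^\infty$ conjugacy with the geodesic flow of a locally symmetric space, and \cite{BCG} shows that the two manifolds are then isometric.

\begin{theorem}[Smooth Splittings \cite{Gh,BFL,BCG}]\label{t:BFL}
If $N$ is closed and negatively curved, and $E_+$ and $E_-$ are $C^\infty$, then $N$ is locally symmetric.
\end{theorem}

\subsection{The Algebraic Hull. The Bundles $F_\pm$}\label{s:hull}

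In this subsection we assume only Condition~\ref{cnd}.

\begin{proposition}[Pure Subbundles]\label{p:pure}
Every nonzero almost smooth invariant subbundle $E'\subset E$ contains a nonzero almost smooth invariant subbundle which lies in $E_+$ or in $E_-$.
\end{proposition}

\begin{proof}
Let $\VV$ be the projection of $\FF$ to $\ext^dE$, and let $\VV'=\FF\cap(\ext^dE\oplus0)$. These bundles are almost smooth and invariant. By \eqref{sand},
\begin{equation}\label{VV}
A\in\VV\, ,\qquad\VV'=\{w\in\VV\mid w\wedge B=0\}\, .
\end{equation}
In a frame of $E_z$, the triple $\xi(z)=(\VV_z,\VV'_z,E'_z)$ is a point of a product of Grassmannians, on which $GL(2d,\real)$ acts algebraically. The orbits of such an action are embedded submanifolds, and the orbit space is countably separated \cite[Chapters 2--3]{Zi}. By ergodicity, $\xi(z)$ lies in a single orbit $GL(2d,\real)/H$ for almost every $z$. Here $H$ is the stabiliser of a triple $(\VV_0,\VV'_0,E'_0)$.

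Let $F_0\subset E'_0$ be a minimal nonzero $H$-invariant subspace. The map $hH\mapsto hF_0$ is smooth and equivariant. Composing it with $\xi$ gives an almost smooth invariant subbundle $F\subset E'$. The stabiliser $H_z\subset GL(E_z)$ of $\xi(z)$ acts irreducibly on $F_z$. We show that $F_z\subset E_{+,z}$ or $F_z\subset E_{-,z}$ for almost every $z$. Ergodicity then ends the proof.

Trivialise $E$ near $z$. By Lusin's theorem and recurrence, for almost every $z$ there are $t_n\to\infty$ with $g_{t_n}z\to z$ and $\xi(g_{t_n}z)\to\xi(z)$. Since the orbit is embedded, there are linear maps $k_n\to\mathrm{id}$ with $k_n\xi(g_{t_n}z)=\xi(z)$. So $h_n=k_n\D g_{t_n}(z)|_E$ belongs to $H_z$. By the cone criterion, $h_n$ is hyperbolic for large $n$, and its expanding and contracting subspaces $E^n_+$ and $E^n_-$ converge to $E_{+,z}$ and $E_{-,z}$.

Fix a large $n$. The eigenvalue of $h_n$ on the line $\ell=\ext^dE^n_+$ is simple in $\ext^dE_z$, and it has strictly the largest modulus. Since $E_{+,z}$ is transverse to $E^n_-$, the lines $h_n^j\real A$ converge to $\ell$ as $j\to\infty$. So $\ell\subset\VV_z$. Since $E^n_+$ is transverse to $E_{-,z}$, \eqref{VV} gives $\VV_z=\VV'_z\oplus\ell$.

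By Mostow's theorem \cite{Mo}, the algebraic group $H_z$ is the semidirect product of its unipotent radical and a subgroup $H'$ all of whose algebraic representations are completely reducible. Moreover, $H'$ can be chosen to contain the semisimple part $h'$ of $h_n$. So $\VV'_z$ has an $H'$-invariant complement in $\VV_z$. On this line $h'$ acts by its eigenvalue on $\VV_z/\VV'_z$, which is the simple top eigenvalue. The line is therefore $\ell$, and $H'$ preserves $E^n_+$.

The unipotent radical acts trivially on the irreducible module $F_z$, so $H'$ acts irreducibly on $F_z$. Hence $F_z\cap E^n_+$ is $F_z$ or zero. In the second case $F_z\subset E^n_-$, because $F_z$ is $h_n$-invariant. Now let $n\to\infty$.
\end{proof}

A sum of almost smooth invariant subbundles is again almost smooth and invariant. So there is a largest such subbundle $F_+$ of $E_+$, and a largest such subbundle $F_-$ of $E_-$. The flip exchanges $F_+$ and $F_-$.

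\begin{corollary}[A Criterion for Local Symmetry]\label{c:crit}
Assume Condition~\ref{cnd}. Then $F_+\ne0$. If $\omega$ is nondegenerate on $F_+\oplus F_-$, then $N$ is locally symmetric.
\end{corollary}

\begin{proof}
The first claim is Proposition~\ref{p:pure} for $E'=E$. For the second, let $E'$ be the symplectic orthogonal of $F_+\oplus F_-$. It meets $F_+\oplus F_-$ trivially, so $E'=0$ by Proposition~\ref{p:pure}. Hence $F_\pm=E_\pm$. The projector onto $E_+$ along $E_-$ is then an almost smooth invariant section of $\Hom(E,E)$. It is $C^\infty$ by Proposition~\ref{p:smooth}, and Theorem~\ref{t:BFL} applies.
\end{proof}

\subsection{Proof of Theorem~\ref{t:main} in Dimension Three}\label{s:three}

Here $d=2$ and $\varphi\equiv h:=\htop>0$. By Corollary~\ref{c:crit} and ergodicity, it suffices to exclude the case where $F_\pm$ are line bundles and $\omega(F_+,F_-)=0$ almost everywhere. Assume that this is the case. We shall construct a continuous line field on the two-sphere.

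Let $\chi>0$ be the Lyapunov exponent of $F_+$. By flip symmetry, the exponent of $F_-$ is $-\chi$. The form $\omega$ identifies $E_\pm/F_\pm$ with the dual of $F_\mp$. Therefore
\begin{equation}\label{pmchi}
\mbox{all Lyapunov exponents of $E$ are equal to $\chi$ or $-\chi$.}
\end{equation}

\smallskip
\emph{An isomorphism from $F_-$ to $F_+$.} The symplectic orthogonal $F_+^\perp=E_+\oplus F_-$ is almost smooth, and
\[
F_+\wedge F_+^\perp=\real A\oplus(F_+\wedge F_-)\, .
\]
Define $\pi\colon F_+\wedge F_+^\perp\to\Hom(F_-,F_+)$ by $\pi(Y\wedge Z)=\omega(Z,\cdot)Y$ for $Y\in F_+$. Its kernel is $F_+\wedge F_-$, so $J=\pi(A)$ is an isomorphism. By Lemma~\ref{l:AB},
\begin{equation}\label{J}
\D g_t\circ J=e^{ht}J\circ\D g_t\, .
\end{equation}
We claim that $J$ is almost smooth. By \eqref{sand}, there is an almost smooth section $(w,1)$ of $\FF$ with $w\in F_+\wedge F_+^\perp$, and it satisfies $w\wedge B=1$. Since $F_-\wedge B=0$ and $A\wedge B=1$, we get $w-A\in F_+\wedge F_-$. So $J=\pi(w)$, which proves the claim.

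\smallskip
\emph{Two invariant two-forms.} Choose an almost smooth section $Y$ spanning $F_-$, and define one-forms on $M$ by
\[
\theta_1=\dd\upsilon(JY,\cdot)\, ,\qquad\theta_2=\dd\upsilon(Y,\cdot)\, .
\]
They are independent, and they vanish on $X$. By \eqref{J}, there are almost smooth functions $f_t\ne0$ such that
\begin{equation}\label{theta}
g_t^*\theta_1=e^{-ht}f_t\,\theta_1\, ,\qquad g_t^*\theta_2=f_t\,\theta_2\, .
\end{equation}
At almost every point we may differentiate \eqref{theta} at $t=0$, along the times which the orbit spends in a set where the $\theta_i$ agree with $C^1$ forms. This gives a function $\psi$ such that
\begin{equation}\label{lie}
\dd\theta_1(X,\cdot)=(\psi-h)\theta_1\, ,\qquad\dd\theta_2(X,\cdot)=\psi\,\theta_2\, .
\end{equation}
In particular, the contraction of $\theta_i\wedge\dd\theta_i$ with $X$ vanishes. This three-form is multiplied by $u^2$ if $\theta_i$ is multiplied by a function $u$. It thus defines an invariant section of $\Hom(F_\pm^{\otimes2},\ext^3E^*)$. By \eqref{pmchi}, the exponents of this bundle are odd multiples of $\chi$. So $\theta_i\wedge\dd\theta_i=0$ by \eqref{zero}, and we can write
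\[
\dd\theta_i=\beta_i\wedge\theta_i\, ,\qquad i=1,2\, ,
\]
where $\beta_i$ is almost smooth and determined modulo $\theta_i$.

By \eqref{lie}, the form $\beta_2-\beta_1-h\upsilon$ vanishes on $X$. By \eqref{theta}, we have $g_t^*\beta_i=\beta_i+\dd f_t/f_t$ modulo $\theta_i$. So $\beta_2-\beta_1-h\upsilon$ defines an invariant section of $E^*/(\real\theta_1\oplus\real\theta_2)$. This section vanishes by \eqref{zero}. Consequently, there is a unique choice of $\beta_1$ and $\beta_2$ such that
\[
\beta_2-\beta_1=h\upsilon\, .
\]
For this choice, uniqueness gives $g_t^*\beta_i=\beta_i+\dd f_t/f_t$ exactly. So the almost smooth two-forms $\omega_i=\dd\beta_i$ are invariant. Using $\dd^2\theta_i=0$, we have
\begin{equation}\label{omegas}
\omega_2-\omega_1=h\,\dd\upsilon\, ,\qquad\omega_i\wedge\theta_i=0\, .
\end{equation}

\smallskip
\emph{The contradiction.} Define an endomorphism $\Pi$ of $E$ by $\omega_2|_E=h\,\omega(\Pi\,\cdot,\cdot)$. By \eqref{omegas}, each $\omega_i$ has rank at most two, and hence so do $\Pi$ and $\Pi-\mathrm{id}$. Since $E$ has rank four, $\Pi$ is a projector of rank two. It is almost smooth and invariant. By Proposition~\ref{p:smooth}, it extends to a smooth projector of rank two on all of $M$, which commutes with $\D g_t$. It therefore preserves $E_+$ and $E_-$. Since $\omega_2$ is antisymmetric, $\Pi|_{E_+}$ and $\Pi|_{E_-}$ are transposes of each other for $\omega$. So both have rank one.

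Thus $\Pi E_+$ is a continuous line subbundle of $E_+$. The differential of $M\to N$ maps $E_{+,v}$ isomorphically onto $v^\perp$. Over a fibre $S^2$ of $M\to N$, it identifies $E_+$ with $TS^2$. But $TS^2$ has no continuous line subbundle. This proves case (i).\qed

\subsection{Proof of Theorem~\ref{t:main} in the Remaining Cases}\label{s:rest}

We now assume only Condition~\ref{cnd}. We need a lemma of Foulon, whose short proof we include.

\begin{lemma}[North--South Dynamics \cite{Fo1}]\label{l:NS}
Let $\gamma$ be a homeomorphism of $S^d$ with fixed points $p\ne q$, such that $\gamma^n\to p$ locally uniformly on $S^d\setminus\{q\}$ and $\gamma^{-n}\to q$ locally uniformly on $S^d\setminus\{p\}$. Then $\gamma$ preserves no $C^0$ foliation of dimension $k$ with $0<k<d$.
\end{lemma}

\begin{proof}
Assume that it does. Let $\phi_p$ and $\phi_q$ be the transverse coordinates of foliation charts centred at $p$ and $q$. Let $Z$ be the set of $x\ne q$ such that $\phi_p(\gamma^nx)=0$ for all large $n$. It is closed and saturated in $S^d\setminus\{q\}$, and it accumulates at $q$. So it meets the plaque of $q$ at points $x$ arbitrarily close to $q$. Join such an $x$ to $\gamma^{-2}x$ by a path in this plaque which avoids $q$. This is possible also if $k=1$. The path lies in $Z$, so a large power $\gamma^n$ maps it into the plaque of $p$. Near the path, $\phi_p\circ\gamma^n=\Psi\circ\phi_q$ for a single germ of homeomorphism $\Psi$. Comparing the two ends, we see that $\Psi$ conjugates the germs induced by $\gamma^2$ on the transversals at $q$ and at $p$. This is impossible, as the first is repelling and the second is attracting.
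\end{proof}

\begin{proof}[Proof in case (ii)]
The curvatures lie in $[-b^2,-1]$ with $b<2$. So $\D g_t$ expands $E_+$, and contracts $E_-$, at rates between $1$ and $b$. The bundles $E_\pm$ are $C^1$ by \cite{HP}. By Corollary~\ref{c:crit}, it suffices to show that the rank $k\ge1$ of $F=F_+$ equals $d$.

For $z'$ in the stable leaf of $z$, let $\HH_{z,z'}\colon E_{+,z}\to E_{+,z'}$ be the derivative of the weak stable holonomy. It commutes with the flow. Since $E_-$ is $C^1$, it is within $O(\dist(z,z'))$ of the identity in charts if $z'\in W(z)$. Consider the version of $F$ which is smooth along almost every stable leaf. For almost every $z$, its Lipschitz constant on $W(g_tz)$ stays bounded along a sequence $t\to\infty$. At these times, the distance between $\HH_{g_tz,g_tz'}F_{g_tz}$ and $F_{g_tz'}$ is $O(e^{-t})$. The map $\D g_{-t}$ multiplies distances in the Grassmannian of $E_+$ by at most $Ce^{(b-1)t}$. Since $b<2$, we get $\HH_{z,z'}F_z=F_{z'}$.

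In the universal cover, taking forward endpoints identifies each strong unstable leaf with the complement of a point in the sphere at infinity $S^d$. The transition maps are weak stable holonomies, so they are $C^1$. By the previous paragraph, $F$ descends to a measurable $\pi_1(N)$-invariant field of $k$-planes on $S^d$. By Lemma~\ref{l:leaf}, this field has a $C^\infty$ version in almost every one of these charts. Two charts cover $S^d$, so the field has a continuous version, which is again invariant.

The Frobenius tensor of $F$ along unstable leaves is an invariant section of $\Hom(\ext^2F,E_+/F)$. The exponents of this bundle are at most $b-2<0$, so the tensor vanishes by \eqref{zero}. In almost every chart, the plane field is thus tangent to a $C^\infty$ foliation. The local leaves consist of the points joined by short $C^1$ paths tangent to the field. Hence these foliations agree on overlaps, and they define a $\pi_1(N)$-invariant foliation of $S^d$. Every nontrivial element of $\pi_1(N)$ acts as in Lemma~\ref{l:NS}. So $k=d$.
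\end{proof}

\begin{proof}[Proof in case (iii)]
Real hyperbolic metrics and their neighbours are covered by case (ii). For the other locally symmetric metrics, suitably rescaled, we have $E_\pm=E_{\pm1}\oplus E_{\pm2}$, where $\D g_t$ multiplies lengths in $E_i$ by $e^{it}$. Identify the unit tangent bundles of nearby metrics by radial projection. Their geodesic vector fields are then $C^2$ close to the symmetric one. For any $\epsilon>0$, on a small enough neighbourhood the splitting persists, with rates within $\epsilon$ of $\pm1$ and $\pm2$. The bundles $E_i$ are $\beta$-H\"older, with exponent $\beta>0$ and constant uniform on the neighbourhood \cite{BP}. We take $2\epsilon<\beta\lambda$, and $\epsilon<1/2$.

The flip exchanges $E_i$ and $E_{-i}$. Comparing rates, $\omega(E_i,E_j)=0$ unless $j=-i$. By Oseledets' theorem, $F_+=F_1\oplus F_2$ with $F_i\subset E_i$. If each $F_i$ is either zero or $E_i$, then $\omega$ is nondegenerate on $F_+\oplus F_-$, and Corollary~\ref{c:crit} applies.

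By Lemma~\ref{l:leaf}, the projection $F_i$ of $F_+$ to $E_i$ has a finite $\beta$-H\"older constant $n(z)$ on almost every plaque $W(z)$. The map $\D g_{-t}$ multiplies distances in the Grassmannian of $E_i$ by at most $Ce^{2\epsilon t}$. So
\[
n(z)\le Ce^{(2\epsilon-\beta\lambda)t}\,n(g_tz)+C_t\, ,
\]
with constants uniform on the neighbourhood. For large $t$, this is an inequality of the form \eqref{maxp}. So $n$ is bounded, and the same holds along unstable leaves. By Hopf's argument, $F_i$ is H\"older on $M$, uniformly on the neighbourhood.

Suppose that $F_i$ is a nonzero proper subbundle of $E_i$ for a sequence of metrics converging to the symmetric one. By Arzel\`a--Ascoli, the symmetric flow has a nonzero proper continuous invariant subbundle of $E_i$. After passing to a finite cover, $M=\Gamma\backslash G/Z$, where $G$ is a connected simple Lie group of rank one and $Z$ is the compact factor of the centraliser of the geodesic subgroup. The subbundle is a continuous $Z$-equivariant map from $\Gamma\backslash G$ to a Grassmannian of a root space, and this map is invariant under the geodesic subgroup. It is constant by Moore's ergodicity theorem \cite[Chapter 2]{Zi}. This contradicts the irreducibility of the action of $Z$ on each root space.
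\end{proof}

\begin{proof}[Proof in case (iv)]
The bundle $F_+$ is a sum of Oseledets lines. By flip symmetry, $F_-$ is the sum of the Oseledets lines with the opposite exponents. The form $\omega$ pairs each Oseledets line with the line of opposite exponent, and with no other. So it is nondegenerate on $F_+\oplus F_-$, and Corollary~\ref{c:crit} applies.
\end{proof}

\begin{appendix}

\section{Smooth Families of Ill-Conditioned Linear Maps}\label{a:svd}

The singular values of the map $Q(x)$ in Lemma~\ref{l:extend} have very different sizes. The following lemma says that, near most points, they can all be followed with bounded relative error.

\begin{lemma}[Following the Singular Vectors]\label{l:svd}
Let $\PP$ be a Euclidean space of dimension $n$, let $\HH$ be a real Hilbert space, and let $\mathbb B\subset\real^{d+1}$ be a ball. Fix $k\ge1$, $b>0$, and constants $C_\beta$. There exist $C,c>0$ such that the following holds for small $\rho$. Let $Q$ be a $C^\infty$ map from $2\mathbb B$ to the linear maps $\PP\to\HH$, with
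\[
\|\partial^\beta Q\|\le C_\beta\rho^{-b}\quad\mbox{for all }\beta\, ,\qquad\|Q(x)P\|\ge\rho^b|P|\, .
\]
Then, for each $x_0\in\mathbb B$ outside a set of measure $C\rho^c$, there are linear maps $P\mapsto P_x$ of $\PP$, smooth on $|x-x_0|\le\rho$, with $P_{x_0}=P$ and
\[
|\partial^\beta_xP_x|\le C\rho^{-|\beta|}|P|\, ,\qquad
\|\partial^\beta_x(Q(x)P_x)\|\le C\rho^{-|\beta|}\|Q(x_0)P\|\, ,\qquad|\beta|\le k\, .
\]
\end{lemma}

\begin{proof}
Let $f=\ext^iQ$ for some $1\le i\le n$, with the Hilbert--Schmidt norm. We have $\|f\|\ge\rho^{nb}$, and each derivative of $f$ is $O(\rho^{-nb})$. Cover $\mathbb B$ by cubes $U$ of a grid of mesh $\rho^{1/2}$. For a large enough fixed degree $l$, the Taylor polynomial $p$ of $f$ approximates $f$ on $3U$ within $\rho^{nb+1}$, together with its derivatives of order at most $k$.

The Remez inequality \cite{BG} says that a real polynomial of degree $2l$ is smaller in modulus than $\epsilon$ times its supremum norm on $U$ only on a proportion $O(\epsilon^{1/2l})$ of $U$. Applied to $\|p\|^2$, it gives $\|p(x_0)\|\ge\rho^{1/8}\sup_U\|p\|$ outside a proportion $O(\rho^c)$ of $U$. Also, $\sup_{3U}\|\partial^\beta p\|\le C\rho^{-|\beta|/2}\sup_U\|p\|$. So, for $x_0$ outside a set of measure $O(\rho^c)$, and for all $i$,
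\begin{equation}\label{rel}
\|\partial^\beta\ext^iQ(x)\|\le\rho^{1/4-|\beta|}\,\|\ext^iQ(x_0)\|\, ,\qquad|x-x_0|\le\rho\, ,\quad1\le|\beta|\le k\, .
\end{equation}

Fix such an $x_0$. Choose an orthonormal basis $P^i$ of $\PP$ with $Q(x_0)P^i=s_ie_i$, where $s_1\ge\dots\ge s_n>0$ and the $e_i$ are orthonormal. Then $\|\ext^iQ(x_0)\|\le Cs_1\cdots s_i$. Set $\Delta_0=1$ and $\Delta_i(x)=\det(\langle Q(x)P^j,e_{j'}\rangle)_{j,j'\le i}$. By \eqref{rel}, we have $\Delta_i(x)\ge s_1\cdots s_i/2$ for $|x-x_0|\le\rho$.

Let $P^i_x$ be the unique vector in $P^i+\mathrm{span}(P^1,\dots,P^{i-1})$ such that $Q(x)P^i_x$ is orthogonal to $e_1,\dots,e_{i-1}$. Then $P^i_{x_0}=P^i$. By Cramer's rule, the coordinates of $P^i_x$ are, up to sign, matrix entries of $\ext^{i-1}Q(x)$ divided by $\Delta_{i-1}(x)$. Moreover, for every $e\in\HH$,
\[
\langle Q(x)P^i_x,e\rangle=
\frac{\langle\ext^iQ(x)(P^1\wedge\dots\wedge P^i),\,e_1\wedge\dots\wedge e_{i-1}\wedge e\rangle}{\Delta_{i-1}(x)}\, .
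\]
So \eqref{rel} gives $|\partial^\beta P^i_x|\le C\rho^{-|\beta|}$ and $\|\partial^\beta(Q(x)P^i_x)\|\le C\rho^{-|\beta|}s_i$. For $P=\sum c_iP^i$, put $P_x=\sum c_iP^i_x$. The claim follows, since $\|Q(x_0)P\|^2=\sum c_i^2s_i^2$.
\end{proof}

\section{A Criterion for Almost Smoothness}\label{a:lusin}

\begin{lemma}[Polynomial Approximation in Measure]\label{l:lusin}
Let $f$ be a measurable function on an open subset of $\real^n$, and let $\delta_j\to0$ be a geometric sequence. Assume that for each $K$ there exists $L$ such that the following holds for almost every $z$. For all large $j$ there is a polynomial $P_j$ of degree at most $L$ with $|f-P_j|\le C(z)\delta_j^K$ on a subset of $\mathbb B(z,\delta_j)$ whose relative measure tends to one as $j\to\infty$. Then $f$ is almost smooth.
\end{lemma}

\begin{proof}
Fix $k$ and take $K=k+1$. The polynomials $P_j$ and $P_{j+1}$ differ by $O(\delta_j^K)$ on a definite proportion of $\mathbb B(z,\delta_j)$. By the Remez inequality, they do so on the whole ball. So their Taylor coefficients of order $i$ at $z$ differ by $O(\delta_j^{K-i})$. The coefficients of order $i\le k$ thus converge to those of a polynomial $P$ of degree at most $k$, with error $O(\delta_j^{K-i})$. The others are $O(j\delta_j^{K-i})$. Hence $|f-P|=O(j\delta_j^{k+1})$ on a subset of $\mathbb B(z,\delta_j)$ whose relative measure tends to one.

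It follows that $(f(w)-P(w))/|w-z|^k$ has approximate limit zero as $w\to z$. By a theorem of Liu and Tai \cite{LT}, a measurable function with this property at almost every point agrees with a $C^k$ function outside a set of arbitrarily small measure.
\end{proof}

\end{appendix}

\end{document}
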